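# Waring rank is quasi-polynomial in border rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a form of degree $d$ and border rank $r$ has Waring rank at most $d\cdot r^{O(\log^2 r)}$. The best previous bound was $d\cdot r^{O(\sqrt r)}$. Our bound holds even when $r$ is only the largest rank of a catalecticant matrix, so partial derivatives determine Waring rank up to a quasi-polynomial and a factor $d$. We deduce it from the fact that every finite scheme of length $r$ lies on a reduced union of $r^{O(\log^2 r)}$ lines. We also show that the bound $d(r-1)$ proposed by Ballico and Bernardi fails for every $r\ge 6$.

## 1. Introduction

Throughout, $K$ is an algebraically closed field of characteristic $0$. The *Waring rank* $\mathrm{WR}(F)$ of a form $F$ of degree $d\geq 1$ is the least number of $d$-th powers of linear forms with sum $F$. The *border rank* $\underline{\mathrm{WR}}(F)$ is the least $r$ such that $F$ lies in the Zariski closure of the set of forms of rank at most $r$. The *catalecticant rank* $\mathrm{cat}(F)$ is the maximum over $i$ of the dimension of the span of the $i$-th order partial derivatives of $F$. Classically,
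$$\mathrm{cat}(F)\le \underline{\mathrm{WR}}(F)\le \mathrm{WR}(F).$$
We ask how far these inequalities can be reversed.

### Previous results

Let $r=\underline{\mathrm{WR}}(F)\ge2$. Ballico and Bernardi [BB12, Question 1] asked whether $\mathrm{WR}(F)\le d(r-1)$. This is known for $r\le4$, and for $r=5$ when $d\ge9$ [LT10, BB13, Bal18]. Forbes [For16] conjectured a bound polynomial in $r$ and $d$.

The known general bounds are much larger. Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov [DGIJL24] proved $\mathrm{WR}(F)\le d\cdot4^r$. Shpilka [Shp25] improved this to
$$\mathrm{WR}(F)\le d\cdot r^{10\sqrt r}.$$
The stronger question, whether the dimension of the space of partial derivatives controls Waring rank, is posed in [RT22, BT24].

### New results

For an integer $r\ge1$ put
$$k=\lfloor 2\log_2 r\rfloor+1,\qquad N(r)=48k(2k+3),\qquad L(r)=r^{4N(r)}.$$
Thus $N(r)=O(\log^2r)$ and $L(r)=r^{O(\log^2 r)}$.

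**Theorem A.** *If $F$ is a form of degree $d$ in any number of variables and $\mathrm{cat}(F)\le r$, then*
$$\mathrm{WR}(F)\le (d+1)\,L(3r^2)=d\cdot r^{O(\log^2r)}.$$
*In particular, this holds if $F$ has border rank at most $r$.*

So families of quasi-polynomial degree and border rank have quasi-polynomial Waring rank. The factor $d$ is necessary, since $x^{d-1}y$ has border rank $2$ and rank $d$.

Theorem A comes from a statement about finite schemes.

**Theorem B.** *Every finite subscheme of $\mathbb A^n$ of length $r$ is contained in a reduced union of at most $L(r)$ lines.*

The same argument gives a Briançon–Skoda theorem. The classical one [BS74, LiT81] says that the integral closure $\overline{I^n}$ lies in $I$, where $n$ is the number of variables. Our exponent does not depend on $n$.

**Theorem C.** *If $I\subset K[y_1,\dots,y_n]$ has colength $r$, then $\overline{I^{N(r)}}\subset I$.*

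The exponent must grow at least logarithmically. For even $n$, the ideal $I=(y_1^2,\dots,y_n^2)$ has colength $2^n$, and $y_1\cdots y_n\in\overline{I^{n/2}}\setminus I$.

Finally, we answer the question of Ballico and Bernardi in the negative, starting from the first border rank for which it was open in large degree.

**Theorem D.** *For every $r\ge6$ and $d>r(2r-3)$ there is a form $F$ of degree $d$ and border rank $r$ with*
$$\mathrm{WR}(F)\ge r(d-2r+3)>d(r-1).$$
*For $r=6$ and $d\ge55$ one can take*
$$F=z_2x_0^{d-1}+z_1x_0^{d-2}x_1+z_0\,(x_0^{d-2}x_2+x_0^{d-3}x_1^2).$$

We do not prove a polynomial upper bound, so Forbes's conjecture remains open.

### Outline

Let $Z$ be a local scheme of length $r$. We project $Z$ to $\mathbb A^s$, with $s=O(\log r)$, so that the ideal of the diagonal in $Z\times_{\mathbb A^s}Z$ is nilpotent of order $O(\log r)$ (§2). After base change to any valuation ring, $Z$ then lies in an infinitesimal neighbourhood of order $O(\log r)$ of one section, and this section is given by rational functions of low degree (§3). These approximate sections glue on an alteration of $\mathbb A^s$. Descending to $\mathbb A^s$ costs another factor $O(\log r)$ in the order (§4). Interpolation then gives Theorems A and B (§5). The proof of Theorem D (§6) is independent of the rest.

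## 2. A projection with nilpotent diagonal

In §§2–4, let $S=K[y_1,\dots,y_n]$, let $I\subset S$ be a $(y_1,\dots,y_n)$-primary ideal of colength $r\ge2$, and let $A=S/I$. With $k$ as above, put
$$s=k+1,\qquad e=48k,\qquad N=N(r)=e(2s+1),\qquad R=K[t_1,\dots,t_s].$$
A *linear form* means a $K$-linear combination of the $y_i$.

The next lemma is a variant of the Eakin–Sathaye theorem [ES76], applied to the diagonal. Its proof uses Kronecker's device of differentiating with respect to the coefficients of generic linear forms.

**Lemma 1.** *There are linear forms $\ell_1,\dots,\ell_s$ such that, when $A$ is made an $R$-algebra by $t_j\mapsto\ell_j$, every linear form $b$ satisfies*
$$(b\otimes1-1\otimes b)^k=0\quad\text{in }A\otimes_RA.$$

*Proof.* Put $\delta_i=y_i\otimes1-1\otimes y_i\in A\otimes_KA$. Let $u_{ji}$ be indeterminates and put $X_j=\sum_iu_{ji}\delta_i$ for $1\le j\le s$.

There are $\binom{2k}{k}\ge2^k>r^2$ monomials of degree $k$ in $X_1,\dots,X_s$. They lie in $(A\otimes_KA)[u]$, which is free of rank $r^2$ over $K[u]$. So there is a nontrivial relation
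$$\sum_{|\beta|=k}p_\beta(u)X^\beta=0,\qquad p_\beta\in K[u].$$
Fix $\gamma$ and a point $u^0$ with $p_\gamma(u^0)\ne0$, and put $\ell_j=\sum_iu^0_{ji}y_i$.

Given $b=\sum_i w_iy_i$, put $\partial_j=\sum_iw_i\,\partial/\partial u_{ji}$ and apply $\partial_1^{\gamma_1}\cdots\partial_s^{\gamma_s}$ to the relation. Modulo $(X_1,\dots,X_s)$, a term survives only if all $k$ derivatives fall on $X^\beta$ and $\beta=\gamma$. Hence
$$\gamma!\,p_\gamma(u)\Big(\sum_i w_i\delta_i\Big)^k\in(X_1,\dots,X_s).$$
Now set $u=u^0$. The quotient of $A\otimes_KA$ by the specialized $X_j$ is $A\otimes_RA$. ∎

We fix this $R$-algebra structure on $A$.

## 3. Centres over valuation rings

Let $\Omega$ be an algebraic closure of $K(t_1,\dots,t_s)$. Let $V\supset R$ be a valuation ring with fraction field $\Omega$ and valuation $v$, of any rank. Monic polynomials over $V$ split into linear factors over $V$.

A finitely presented torsion $V$-module is a finite direct sum of modules $V/(a_i)$, by Smith normal form. Suppose that such a module $C$ is also a $V$-algebra. Then $C$ and $1\in C$ have the same annihilator. Projecting to a suitable summand and rescaling gives:

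$(*)$ The annihilator of $C$ is a principal ideal $(a_C)$, and there is a $V$-linear map $\mu:C\to V/(a_C)$ with $\mu(1)=1$.

This applies to $B=V\otimes_RA$, which is torsion because the $t_j$ are nilpotent in $A$. Write $(a)$ for the annihilator of $B$. In Lemmas 2 and 3 we assume $B\ne0$, so $a$ is a nonzero nonunit.

**Lemma 2.** *For every linear form $b$ there is $\theta\in V$ with $(b-\theta)^{4k}=0$ in $B$.*

*Proof.* By Lemma 1, $\delta=b\otimes1-1\otimes b$ satisfies $\delta^k=0$ in $B\otimes_VB$. Applying $\mathrm{id}\otimes\mu$ gives a monic polynomial $p\in V[z]$ of degree $k$ with $p(b)=0$. So $B$ is an algebra over $\Lambda=V[z]/(p)$.

Choose $\sigma\in V$ with $\sigma^{2k}=a$. Group the roots of $p$ into congruence classes modulo $\sigma$, and write $p=\prod_jp_j$ accordingly. Choose a root $\theta_j$ of each $p_j$, and put $k_j=\deg p_j$ and
$$\Lambda_j=V[w]\big/\big(\sigma^{-k_j}p_j(\theta_j+\sigma w)\big),\qquad\Lambda'=\prod_j\Lambda_j.$$
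The polynomial defining $\Lambda_j$ is monic with coefficients in $V$. The maps $z\mapsto\theta_j+\sigma w$ define a homomorphism $\Lambda\to\Lambda'$.

We claim that its image contains $\sigma^k\Lambda'$. For $0\le i<k_j$, the element $(z-\theta_j)^i\,p/p_j$ maps to zero in every factor except $\Lambda_j$. In $\Lambda_j$ it maps to
$$\Big(\sigma^i\prod_{\theta'}(\theta_j-\theta')\Big)\,\varepsilon_jw^i,\qquad\text{where }\varepsilon_j=\prod_{\theta'}\Big(1+\frac{\sigma w}{\theta_j-\theta'}\Big)$$
and $\theta'$ runs over the roots of $p/p_j$, with multiplicity. Since $v(\theta_j-\theta')<v(\sigma)$, the scalar in front divides $\sigma^k$. For the same reason $\varepsilon_j\in1+\mathfrak m_V\Lambda_j$ is a unit, so the elements $\varepsilon_jw^i$ form a basis of $\Lambda_j$. This proves the claim.

Both $\Lambda$ and $\Lambda'$ are free of rank $k$ over $V$, so $\Lambda\to\Lambda'$ is injective. Multiplication by $\sigma^k$ on $\Lambda$ therefore factors $\Lambda$-linearly through $\Lambda'$. Consequently $\sigma^k$ kills the kernel of
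$$B\longrightarrow\prod_jC_j,\qquad C_j=B\otimes_\Lambda\Lambda_j.$$

Each $C_j$ is a finitely presented torsion $V$-module. Choose $j$ for which the annihilator $(\tau)$ of $C_j$ is smallest. Then $\tau$ kills every factor, so $\sigma^k\tau\in(a)$, that is, $\tau\in(\sigma^k)$. By $(*)$ there is a $V$-linear map $\nu:C_j\to V/(\sigma^k)$ with $\nu(1)=1$.

In $B\otimes_VC_j$ we have
$$(b-\theta_j)\otimes1=\delta+\sigma(1\otimes w).$$
Since $\delta^k=0$, the $2k$-th power of this element is divisible by $\sigma^k$. Applying $\mathrm{id}\otimes\nu$ gives $(b-\theta_j)^{2k}\in\sigma^kB$. Squaring finishes the proof. ∎

Next we approximate $\theta$ by a rational function of low degree. Choose $\eta\in V$ with $\eta^{12k}=a$.

**Lemma 3.** *For $b$ and $\theta$ as in Lemma 2, there are $P,Q\in R$ of degree at most $2r$, with $Q\neq0$, such that $P/Q\in\theta+\eta V$.*

*Proof.* We first construct an explicit map $\mu$. Identify $A$ with $K^r$. As an $R$-module, $A$ is the cokernel of the $r\times rs$ matrix with blocks $t_j-\ell_j$, whose entries have degree at most $1$. Choose an $r\times r$ submatrix $D$ whose determinant is nonzero and has least valuation. By Cramer's rule, $B=V^r/DV^r$. So $D^{-1}$ embeds $B$ in $(\Omega/V)^r$.

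The vector $1_A$ has annihilator $(a)$ in $B$. Hence some coordinate of $D^{-1}1_A$ has valuation $-v(a)$. For $x\in A$, let $\varphi(x)\in R$ be the same coordinate of $\mathrm{adj}(D)x$. It has degree at most $r$. Since $aB=0$, we have $\varphi(x)/\varphi(1)\in V$. The $V$-linear extension of $x\mapsto\varphi(x)/\varphi(1)$ sends $DV^r$ into $(a)$, so it induces $\mu:B\to V/(a)$ with $\mu(1)=1$.

Put
$$E(z)=\sum_{i\ge0}\frac{\varphi(b^i)}{\varphi(1)}\frac{z^i}{i!}\in V[[z]].$$
Modulo $a$, the series $\exp(-\theta z)E(z)$ equals $\sum_i\mu((b-\theta)^i)z^i/i!$. Hence $E\equiv\exp(\theta z)G\pmod a$ for some $G\in V[z]$ with $\deg G<4k$ and $G(0)=1$. Write
$$H=G(z)G(-z)=\sum h_jz^j,\qquad H^*=G'(z)G(-z)=\sum h_j^*z^j.$$
Then
$$E(z)E(-z)\equiv H,\qquad E'(z)E(-z)\equiv\theta H+H^*\pmod a.\tag{1}$$

Consider the Gauss valuation $\tilde v(\sum g_jz^j)=\min_j\,(v(g_j)-jv(\eta))$. We have $\tilde v(G')\ge\tilde v(G)+v(\eta)$. Since $\tilde v$ is additive on products, $\tilde v(H^*)\ge\tilde v(H)+v(\eta)$.

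Choose an index $j<8k$ attaining the minimum in $\tilde v(H)$. Then $h_j^*\in\eta h_jV$. Since $h_0=1$, we also have $v(h_j)\le jv(\eta)$, and so $a\in\eta h_jV$.

The coefficients of $z^j$ on the left sides of (1) have the form $Q/\varphi(1)^2$ and $P/\varphi(1)^2$, with $P,Q\in R$ of degree at most $2r$. They lie in $h_j(1+\eta V)$ and $h_j(\theta+\eta V)$ respectively. As $\eta$ is a nonunit, $Q\ne0$ and $P/Q\in\theta+\eta V$. ∎

For a vector $c=(c_1,\dots,c_n)$, write $(y-c)$ for the ideal generated by the $y_i-c_i$.

**Proposition 4.** *For every $V$ as above there are $0\ne\rho\in V$ and $c\in V^n$ such that:*

1. *$\rho^{32k}B=0$, and there is a $V$-linear map $B\to V/(\rho^{32k})$ sending $1$ to $1$;*
2. *$(y-c)^{16k}B=0$;*
3. *each $c_i$ is a quotient of elements of $R$ of degree at most $2r$.*

*Proof.* If $B=0$, take $\rho=1$ and $c=0$. Otherwise choose $\rho$ with $\rho^{32k}=a$. Then property 1 is $(*)$.

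For each linear form $b$, choose $\theta_b$ as in Lemma 2. By Lemma 3, choose $c_i\equiv\theta_{y_i}\pmod\eta$ with property 3.

Let $b,b'$ be linear forms and $\alpha\in K$. In $B$, the scalar $\theta_{b+\alpha b'}-\theta_b-\alpha\theta_{b'}$ is a sum of three elements whose $4k$-th powers vanish. Its $12k$-th power therefore lies in $(a)=(\eta^{12k})$, and the scalar itself lies in $(\eta)$. So $b\mapsto\theta_b$ is $K$-linear modulo $\eta$.

For $b=\sum u_iy_i$ with $u_i\in K$, we obtain
$$\sum_iu_i(y_i-c_i)\in(b-\theta_b)+\eta V.$$
The $16k$-th power of this element vanishes in $B$. In characteristic $0$, these powers span all forms of degree $16k$ in the $y_i-c_i$. This proves property 2. ∎

## 4. Gluing and descent

**Proposition 5.** *There are a smooth variety $Y$, a projective, surjective, generically finite morphism $\pi:Y\to\operatorname{Spec}R$, and an ideal sheaf $\mathfrak b\subset\mathcal O_Y[y_1,\dots,y_n]$ such that:*

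1. *$Y$ has a finite affine open cover $(U_\alpha)$ with $\mathfrak b|_{U_\alpha}=(\rho_\alpha,\,y-c_\alpha)$, where $\rho_\alpha\ne0$ and $c_\alpha$ are regular on $U_\alpha$, and each coordinate of $c_\alpha$ is a quotient of elements of $R$ of degree at most $2r$;*
2. *$I\subset\Gamma(Y,\mathfrak b)$;*
3. *$\mathfrak b^{e}$ annihilates $\mathcal B=\mathcal O_Y\otimes_RA$.*

*Proof.* Properties 1 and 2 of Proposition 4 involve finitely many elements of $V$ and finitely many identities. So they hold over a finitely generated $R$-subalgebra $R_V\subset V$, and then over every $R_V$-algebra.

The Zariski–Riemann space of valuation rings of $\Omega$ containing $R$ is quasi-compact, and the condition of containing $R_V$ is open. Hence there are finitely many of these algebras, say $R_1,\dots,R_m$, such that every such valuation ring contains one of them.

Normalize $\operatorname{Spec}R$ in a finite field extension containing all the $R_i$. Take the closure of the graph of their finitely many generators, and resolve singularities. This gives a smooth $Y$, projective over $\operatorname{Spec}R$, on which each generator $g$ defines a morphism to $\mathbb P^1$.

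Let $x\in Y$. Choose a valuation ring $V$ of $\Omega$ dominating $\mathcal O_{Y,x}$, and choose $R_i\subset V$. If a generator $g$ of $R_i$ were not in $\mathcal O_{Y,x}$, then $1/g\in\mathfrak m_x\subset\mathfrak m_V$, a contradiction. So $R_i$ consists of functions regular near $x$. Thus $Y$ has a finite affine cover carrying data $(\rho_\alpha,c_\alpha)$ as in Proposition 4, with $\mathcal B$ in place of $B$.

On $U_\alpha$, the kernel of $\mathcal O_Y\to\mathcal B$ is $(\rho_\alpha^{32k})$, by Proposition 4(1). Since $Y$ is normal, we get:

$(**)$ A local function $h$ on $U_\alpha$ with $h^{32k}=0$ in $\mathcal B$ lies in $(\rho_\alpha)$.

On an overlap $U_\alpha\cap U_\beta$, this applies to $\rho_\beta$ and to the coordinates of $c_\alpha-c_\beta=(y-c_\beta)-(y-c_\alpha)$. By symmetry, the ideals $(\rho_\alpha,y-c_\alpha)$ agree on overlaps. They glue to an ideal $\mathfrak b$.

For $g\in I$, the image of $g(c_\alpha)$ in $\mathcal B$ lies in $(y-c_\alpha)\mathcal B$. By $(**)$, $g(c_\alpha)\in(\rho_\alpha)$, and so $g\in\mathfrak b$. Finally, $\mathfrak b^{48k}\subset(\rho_\alpha^{32k})+(y-c_\alpha)^{16k}$ annihilates $\mathcal B$. ∎

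The main step is the following containment.

**Proposition 6.** *$S\cap\Gamma(Y,\mathfrak b^N)\subset I$.*

We use two standard facts.

**Splitting.** The map $R\to\mathbf R\Gamma(Y,\mathcal O_Y)$ has a left inverse in the derived category of $R$-modules (see [Kov00, Bha12]). Indeed, its composite with the map induced by the Jacobian $\mathcal O_Y\to\omega_Y$ and with the trace $\mathbf R\Gamma(Y,\omega_Y)\to\omega_R\cong R$ is multiplication by $\deg\pi$. Cohomological proofs of Briançon–Skoda theorems go back to [LiT81], and derived splittings are used for this purpose in [MMRS25].

**Ghost lemma.** Consider complexes with filtrations $C=F^0\supset\dots\supset F^m=0$. A composite of $m$ filtered chain maps, each inducing zero on the homology of every $F^i/F^{i+1}$, induces zero on homology. Indeed, each map sends a cycle in $F^i$ to a cycle homologous to one in $F^{i+1}$.

*Proof of Proposition 6.* Locally, $\mathfrak b^j$ is a free $\mathcal O_Y$-module with basis $\rho^{\max(j-|\beta|,0)}(y-c)^\beta$, for $\beta\in\mathbb N^n$. For a quasi-coherent $\mathcal O_Y[y]$-module $H$, let $\Phi_j(H)$ be the Koszul complex of the operators
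$$y_i\otimes1-1\otimes y_i\quad(1\le i\le n)\qquad\text{on }\ \mathfrak b^j\otimes_{\mathcal O_Y}H.$$
The functor $\Phi_j$ is exact. We extend it to bounded complexes by taking total complexes. There are natural maps $\Phi_{j+1}(H)\to\Phi_j(H)$, and multiplication gives a natural map $\Phi_0(H)\to H$.

*Step 1. If $\mathfrak bH=0$, then $\Phi_{j+1}(H)\to\Phi_j(H)$ is zero on homology sheaves.*

The claim is local. Put $z=y-c$. Since $y_i$ acts on $H$ as $c_i$, we have $\Phi_j(H)=\mathrm{Kos}(z;\mathfrak b^j)\otimes_{\mathcal O_Y}H$. View the Koszul complex as a complex of differential forms in $z$, with differential given by contraction with the Euler vector field. Grade it by $\deg z_i=\deg dz_i=1$.

The de Rham differential in $z$ is $\mathcal O_Y$-linear and maps $\mathrm{Kos}(z;\mathfrak b^{j+1})$ into $\mathrm{Kos}(z;\mathfrak b^j)$. In degree $m>0$, Cartan's formula shows that $1/m$ times this map is a null-homotopy of the inclusion. (Compare the use of derivatives in [HH13].) In degree $0$, the inclusion is $\rho^{j+1}\mathcal O_Y\to\rho^j\mathcal O_Y$. This becomes zero after tensoring with $H$, because $\rho H=0$.

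*Step 2. If $\mathfrak b^eH=0$, then $\Phi_{j+e}(H)\to\Phi_j(H)$ is zero on homology sheaves.*

Filter $H$ by the submodules $\mathfrak b^iH$, and apply Step 1 and the ghost lemma.

*Step 3. Globalization.*

Let $P$ be the Koszul complex of $t_1-\ell_1,\dots,t_s-\ell_s$ on $R\otimes_KA$. It is an $R$-free resolution of $A$. Put $G=\mathcal O_Y\otimes_RP$, with $y$ acting through $A$. The homology sheaves $H_q(G)$ vanish unless $0\le q\le s$. Being Koszul homology, they are modules over $H_0(G)=\mathcal B$, so they are killed by $\mathfrak b^e$.

Let $\tau_qG\subset G$ be the canonical truncation, which has the same homology as $G$ in degrees $\ge q$ and none below. Then $\tau_qG=G$ for $q\le0$ and $\tau_qG=0$ for $q>s$. The quotient $\tau_qG/\tau_{q+1}G$ maps quasi-isomorphically to $H_q(G)$ placed in degree $q$.

Embed $Y$ in a projective space over $R$. Since $\dim Y=s$, the complements of $s+1$ general hyperplanes form an affine open cover of $Y$. Let $\check C^\bullet$ denote the alternating Čech complex for this cover. It lives in degrees $0,\dots,s$. Put
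$$T_j=\operatorname{Tot}\check C^\bullet(\Phi_j(G)),\qquad F^iT_j=\bigoplus_{p=0}^s\check C^p\big(\Phi_j(\tau_{i-p}G)\big).$$
This is a filtration by subcomplexes with $F^0=T_j$ and $F^{2s+1}=0$.

The Čech differential maps $F^i$ into $F^{i+1}$. So $F^i/F^{i+1}$ is naturally quasi-isomorphic to a direct sum of shifts of complexes $\Gamma(U,\Phi_j(H_q(G)))$ with $U$ affine. By Step 2, the map $T_{j+e}\to T_j$ is zero on the homology of every graded piece. Since $N=e(2s+1)$, the ghost lemma shows that $T_N\to T_0$ is zero on homology.

Now let $f\in S\cap\Gamma(Y,\mathfrak b^N)$. The global section $f\otimes1$ of $\mathfrak b^N\otimes G_0$ is a cycle in $T_N$. Its image under
$$T_N\to T_0\to\operatorname{Tot}\check C^\bullet(G)=\check C^\bullet(\mathcal O_Y)\otimes_RP$$
is therefore a boundary. This image represents the image of the class of $f$ under
$$A=H_0(P)\longrightarrow H_0\big(\check C^\bullet(\mathcal O_Y)\otimes_RP\big).$$
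By the splitting, this last map is injective. Hence $f=0$ in $A$. ∎

## 5. The upper bounds

### Proof of Theorem C

By primary decomposition and translation, we may assume that $I$ is as in §2, the case $r=1$ being trivial. Let $f\in\overline{I^N}$.

On $U_\alpha$, the substitution $y=c_\alpha+\rho_\alpha w$ maps $I$ into the ideal $(\rho_\alpha)$ of the normal domain $\mathcal O(U_\alpha)[w]$. It therefore maps $f$ into $(\rho_\alpha^N)$. This says that the coefficient of $(y-c_\alpha)^\beta$ in $f$ is divisible by $\rho_\alpha^{N-|\beta|}$ whenever $|\beta|<N$. Thus $f\in\Gamma(Y,\mathfrak b^N)$, and Proposition 6 gives $f\in I$. ∎

### Proof of Theorem B

Since $N(r)$ is nondecreasing, $L(r)+L(r')\le L(r+r')$. So we may assume that the scheme is local, supported at the origin, and of length $r\ge2$. Passing to its linear span, we may assume that $n\le r-1$. We keep the notation of §§2–4.

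*Step 1. Few charts suffice.* Put $J_\alpha=S\cap\Gamma(U_\alpha,\mathfrak b^N)$. Propositions 5 and 6 give
$$I^N\subset J_\alpha,\qquad\bigcap_\alpha J_\alpha\subset I.$$
A reduced Gröbner basis of $I$ has at most $nr\le r^2$ elements, since each leading monomial is a variable times a standard monomial. Hence
$$\dim S/I^N=\sum_{j<N}\dim I^j/I^{j+1}\le\sum_{j<N}r^{2j+1}\le r^{2N}.$$
So there is a set $\mathcal A$ of at most $r^{2N}$ indices with $\bigcap_{\alpha\in\mathcal A}J_\alpha\subset I$. Since $(y-c_\alpha)^N\subset\mathfrak b^N$ on $U_\alpha$, we obtain:

$(***)$ If all derivatives of $f\in S$ of order $<N$ vanish at $c_\alpha\in K(t)^n$ for every $\alpha\in\mathcal A$, then $f\in I$.

*Step 2. From derivatives to points.* Choose a set $W\subset K^n$ on which no nonzero polynomial of degree $<N$ vanishes identically, with $|W|\le(n+1)^N\le r^N$. The same property then holds for polynomials with coefficients in $K(t)$.

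Suppose that
$$f(c_\alpha(t)+\tau w)=0\ \text{ in }K(t)[\tau]\qquad\text{for all }\alpha\in\mathcal A,\ w\in W.\tag{2}$$
Then each homogeneous Taylor component of $f$ at $c_\alpha$ of degree $<N$ vanishes on $W$, and so is zero. By $(***)$, $f\in I$.

Write the coordinates of $c_\alpha$ over a common denominator $q$, with numerators and denominator of degree at most $2rn$. If $\deg f<r$, then $q^rf(c_\alpha+\tau w)$ is a polynomial in $s+1$ variables of degree at most $r(2rn+1)<2r^3$. So for each pair $(\alpha,w)$, condition (2) imposes at most $(2r^3)^{s+1}$ independent linear conditions on such $f$. These conditions are spanned by evaluations at points of $K^n$.

Consequently there is a set $\Sigma\subset K^n$ with
$$|\Sigma|\le r^{3N}(2r^3)^{s+1}\le r^{4N}$$
such that every polynomial of degree $<r$ vanishing on $\Sigma$ lies in $I$.

*Step 3. From points to lines.* For each point of $\Sigma$, choose a line containing it and the origin. If $f$ vanishes on these lines, then so do its homogeneous components. Those of degree $<r$ lie in $I$ by Step 2. The others lie in $(y)^r\subset I$. So the ideal of the union of the lines is contained in $I$. ∎

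### Products in commutative algebras

**Corollary 7.** *Let $A$ be a commutative $K$-algebra of dimension $r$, and let $d\ge1$. There are $M\le(d+1)L(r)$ linear functionals $\chi_j:A\to K$ and elements $e_j\in A$ such that*
$$a_1\cdots a_d=\sum_{j=1}^M\chi_j(a_1)\cdots\chi_j(a_d)\,e_j\qquad\text{for all }a_1,\dots,a_d\in A.$$

*Proof.* Embed $\operatorname{Spec}A$ in the affine space $A^*$ by the multiplication map $m:\operatorname{Sym}A\to A$. Take lines as in Theorem B, and choose $d+1$ points on each line. Call all these points $\chi_j$.

A polynomial $f\in\operatorname{Sym}A$ of degree at most $d$ that vanishes at all the $\chi_j$ vanishes on the lines, so $m(f)=0$. Hence there are $e_j\in A$ with $m(f)=\sum_jf(\chi_j)e_j$ for all $f$ of degree at most $d$. Apply this to the product $a_1\cdots a_d\in\operatorname{Sym}^dA$. ∎

This also gives a quasi-polynomial answer to a question of Ramya and Tengse [RT22] on read-once oblivious branching programs. Suppose that $f=u^{T}M_1(x_1)\cdots M_n(x_n)v$, where the coefficients of the matrix polynomials $M_i$ are pairwise commuting $w\times w$ matrices. Apply Corollary 7 to the algebra they generate. It shows that $f$ is a sum of $(n+1)L(w^2)=n\cdot w^{O(\log^2w)}$ products of univariate polynomials.

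### Proof of Theorem A

We may assume $F\ne0$. It suffices to write
$$F(x)=\lambda\big(T_x^{\,d}\big),\tag{3}$$
where $x\mapsto T_x$ is a linear map to a commutative algebra of dimension at most $3r^2$, and $\lambda$ is a linear functional. Corollary 7 then gives $F(x)=\sum_j\lambda(e_j)\chi_j(T_x)^d$, and the scalars can be absorbed into the powers.

Let $A=K[\partial_1,\dots,\partial_n]/F^\perp$ be the apolar algebra of $F$, where $F^\perp$ is the ideal of differential operators killing $F$. It is graded Gorenstein of socle degree $d$, and $\dim A_i\le r$ for all $i$. Write $x$ also for the element $\sum x_i\partial_i\in A_1$. Then $F(x)=\lambda_0(x^d)$, where $\lambda_0(D)=DF/d!$ on $A_d$.

If $d<3r$, then $\dim A\le(d+1)r\le3r^2$, and we are done.

Suppose that $d\ge3r$. The reduction to a small algebra is known in this range (see [BuB14]), and we include a short proof. Since $\dim A_r\le r$, Green's hyperplane restriction theorem [Gre89] gives $A_r=\ell A_{r-1}$ for a general $\ell\in A_1$. So $\ell:A_i\to A_{i+1}$ is surjective for $i\ge r-1$. By Gorenstein duality it is injective for $i\le d-r$. In particular, it is bijective for $r\le i\le2r$.

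Define $T_x\in\operatorname{End}(A_r)$ by $\ell\,T_x(a)=xa$. By induction,
$$\ell^j\,T_{x^{(1)}}\cdots T_{x^{(j)}}(a)=x^{(1)}\cdots x^{(j)}a.$$
Taking $j=2$ shows that the $T_x$ commute. Taking $j=r$ and $a=\ell^r$ shows that $T_x^r(\ell^r)=x^r$. Therefore
$$F(x)=\lambda_0(x^{d-r}x^r)=\lambda_0\big(\ell^{d-r}\,T_x^d(\ell^r)\big).$$
This has the form (3) in the algebra generated by the $T_x$, which has dimension at most $r^2$. ∎

## 6. The Ballico–Bernardi bound fails

Let $\Gamma$ be a finite reduced set in projective space, with Hilbert function $h$, and put $\Delta h(i)=h(i)-h(i-1)$. We use two known results.

* **Macaulay's bound.** If $\Delta h(i)\le i$, then $\Delta h(i+1)\le\Delta h(i)$.
* **Bigatti–Geramita–Migliore** [BGM94, Theorem 3.6]. If $\Delta h(j)=\Delta h(j+1)=c$ with $0<c\le j$, then the forms of degree at most $j$ in $I_\Gamma$ generate the ideal of a reduced curve of degree $c$, possibly with isolated points.

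If instead $\Delta h(j)=0$, then $I_\Gamma$ is $j$-regular, so these forms generate $I_\Gamma$ itself.

### Proof of Theorem D

*The form.* Put
$$A=K[u,v]/(u^2-v^3,\,g),\qquad g=\begin{cases}v^{r/2}&r\text{ even},\\ uv^{(r-3)/2}&r\text{ odd}.\end{cases}$$
This is $K[\tau^2,\tau^3]/(\tau^r)$, a local complete intersection of length $r$. Let $\mathfrak m$ be its maximal ideal. Since $r\ge6$, we have $g\in(u,v)^3$. So $\dim\mathfrak m/\mathfrak m^2=2$, and the kernel of $\operatorname{Sym}^2(\mathfrak m/\mathfrak m^2)\to\mathfrak m^2/\mathfrak m^3$ is spanned by $u^2$. A product of two independent linear forms is not a multiple of $u^2$. Hence:

$(\dagger)$ Two elements that generate $\mathfrak m$ have nonzero product.

As $A$ is Gorenstein, there is a functional $\lambda$ for which $(a,b)\mapsto\lambda(ab)$ is nondegenerate. Define a form on the vector space $A$ by $F(a)=\lambda(a^d)$. For $r=6$ we have $A=K[u,v]/(u^2,v^3)$. Taking $\lambda$ to be the coefficient of $uv^2$ and rescaling the variables gives the form displayed in the theorem.

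Embed $Z=\operatorname{Spec}A$ in $\mathbb P^{r-1}=\operatorname{Proj}\operatorname{Sym}A$. It spans $\mathbb P^{r-1}$, and $(I_Z)_j$ is the kernel of the multiplication map $\operatorname{Sym}^jA\to A$. This map is surjective for $j\ge1$. By nondegeneracy of the pairing,
$$(F^\perp)_j=(I_Z)_j\qquad\text{for }1\le j\le d-1.\tag{4}$$
In particular $\mathrm{cat}(F)=r$. A complete intersection is smoothable, so the multiplication of $A$ is a limit of multiplications isomorphic to that of $K^r$. For each of these, $\lambda(a^d)$ is a sum of at most $r$ powers. Therefore $\underline{\mathrm{WR}}(F)=r$.

*The rank.* Let $\Gamma\subset\mathbb P^{r-1}$ be the set of points of a minimal Waring decomposition of $F$. Then $I_\Gamma\subset F^\perp$, and so $h(1)=r$. We claim that
$$\Delta h(i)\ge r\qquad\text{for }r-1\le i\le d-r.\tag{5}$$

Suppose that $\Delta h(i)\le r-1$ for such an $i$. By Macaulay's bound, $\Delta h$ is nonincreasing from $i$ on. So $\Delta h(j)=\Delta h(j+1)\le r-1$ for some $j$ with $i\le j\le i+r-1\le d-1$.

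The forms of degree at most $j$ in $I_\Gamma$ therefore define a reduced scheme $X$ of dimension at most one, whose one-dimensional part has degree at most $r-1$. By (4), $Z\subset X$. Let $C$ be the connected component of $X$ containing $Z$. Since $Z$ is nonreduced, $C$ is a connected reduced curve. It has degree at most $r-1$ and spans $\mathbb P^{r-1}$.

Let $p$ be the support of $Z$. Order the irreducible components $C_1,\dots,C_m$ of $C$ so that $C_1,\dots,C_b$ are those through $p$, and so that each component after the first meets an earlier one. Then
$$r-1=\dim\langle C\rangle\le\sum_l\dim\langle C_l\rangle\le\sum_l\deg C_l\le r-1.$$
Equality holds throughout. So each $C_l$ is a rational normal curve, and in particular is smooth. Moreover, in an affine chart with origin $p$, the spans of $C_1,\dots,C_b$ are linearly independent subspaces.

Choose coordinates adapted to this direct sum. In the $l$-th block, choose a coordinate $w_l$ that is a local parameter of $C_l$ at $p$. Every coordinate in that block vanishes on the other components through $p$, and so is a multiple of $w_l$ in the reduced ring $\mathcal O_{C,p}$. Thus $w_1,\dots,w_b$ generate the maximal ideal of $\mathcal O_{C,p}$, and $w_lw_{l'}=0$ for $l\ne l'$.

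Since $A$ is a quotient of $\mathcal O_{C,p}$ of embedding dimension two, two of the $w_l$ generate $\mathfrak m$. This contradicts $(\dagger)$ and proves (5).

Summing (5) gives
$$\mathrm{WR}(F)=|\Gamma|\ge h(r-2)+r(d-2r+2)\ge r(d-2r+3).$$
This exceeds $d(r-1)$ when $d>r(2r-3)$. ∎
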